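\documentclass{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\A{\mathcal A}
\def\e{\epsilon}
\def\lk{\operatorname{lk}}
\def\type{\operatorname{type}}

\begin{document}

\title{Random walks and the loop expansion of the Kontsevich integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garoufalidis and Loebl conjectured that each subdiagonal of the colored Jones function counts random walks on a knot projection. We prove the universal form of this statement. For every $n$, the $n$th term of the loop expansion of the Kontsevich integral, and even of its rational lift, is given by one finite formula, valid for all knot diagrams, which counts walks between $O(n)$ crossings. Hence this term can be computed in time $c^{O(n)}$ from a diagram with $c$ crossings. Under the Exponential Time Hypothesis the exponent is optimal up to a factor $\log n$, already for the colored Jones function.
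\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}

Write the colored Jones function of a knot $K$ as $\sum_{m\le k}a_{k,m}h^k\lambda^m$. Its $n$th \emph{subdiagonal} consists of the coefficients with $k-m=n$. The diagonal is the inverse of the Alexander polynomial $\Delta_K$ \cite{BG}, and the other subdiagonals are expansions of rational functions \cite{Ro}. These facts reflect a property of the Kontsevich integral, proved by Kricker \cite{Kr} and Garoufalidis--Kricker \cite{GK}. For $n\ge1$, the part of its logarithm with $n+1$ loops is the expansion of an invariant $z_n(K)$, which is a finite combination of trivalent graphs with edges labeled by rational functions. The sequence $\Delta_K,z_1,z_2,\dots$ determines every rational Vassiliev invariant. The $z_n$ are defined by surgery and formal Gaussian integration, and the definition does not show how they depend on a projection of $K$.

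In \cite{GL1}, Garoufalidis and Loebl raised the problem of understanding these terms, both for the colored Jones function and for the Kontsevich integral. They conjectured that each subdiagonal is a count of random walks on a projection, and gave evidence at the level of weight systems. The walk goes back to Jones and to Lin--Tian--Wang \cite{LTW}, and the diagonal is the zeta function of its closed paths \cite{LW}.

Much is now known when an $R$-matrix is available. For $\mathfrak{sl}_2$, Rozansky's expansion around the Burau representation \cite{Ro} was developed by Bar-Natan and van der Veen into a calculus of perturbed Gaussians, which gives formulas in the Green function of the walk and polynomial time algorithms \cite{BV1,BV2}. See \cite{GL2,Na} for other state sums over paths. The $z_n$ are not defined by an $R$-matrix, and Lie algebras do not detect all of the Kontsevich integral \cite{Vo}. Ohtsuki \cite{Oh} expressed $z_1$ through finite type invariants of the spine of a Seifert surface. The invariant $\theta$ of \cite{BV3} is a count of walks which its authors conjecture to be the $2$-loop polynomial. For three or more loops we know of no formula in terms of walks, even a conjectural one.

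Here we show that such a formula exists at every loop order.

\subsection{Statement of the results}

Let $D$ be a diagram of an oriented long knot with $c$ crossings. Number its edges $1,\dots,2c+1$ along the knot. Each edge $a\le2c$ ends by passing over or under a crossing, and we identify it with that \emph{passage}.

A walker follows the orientation. On the lower strand of a crossing it goes straight on, with weight $1$. On the upper strand of a crossing of sign $s$, it goes straight on with weight $t^s$, or drops to the outgoing lower edge with weight $1-t^s$. Let $P$ be the matrix of these weights on the edges $1,\dots,2c$. The \emph{Green function}
$$
g=(I-P)^{-1}=\sum_{k\ge0}P^k
$$
has as its entry $g_{ab}$ the total weight of the walks from $a$ to $b$. The sum converges in $\BQ[[t-1]]$, since $P$ is nilpotent at $t=1$. The matrix $I-P$ is the Fox matrix of a Wirtinger presentation, so its determinant is $\Delta_K$ up to a unit.

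Let $D^0$ be the \emph{descending} diagram with the same projection: each crossing is met first on its upper strand. It is a diagram of the unknot. Denote its matrices by $P^0$ and $g^0$. The entries of $g^0$ count the finitely many paths which only jump forward, so they are Laurent polynomials.

\begin{example}
The positive trefoil has a diagram whose crossings have (upper, lower) passages $(1,4)$, $(5,2)$, $(3,6)$. The only cycle of the walk is $3\to4\to5\to3$, of weight $t(1-t)$, so $g_{33}=1/(t^2-t+1)$. In $D^0$ the second crossing is switched. The paths $2\to6$ and $2\to3\to4\to5\to6$ give $g^0_{26}=(1-t^{-1})+1$.
\end{example}

Let $x=(x_1,\dots,x_k)$ be a tuple of crossings, with repetitions allowed, and let $a_{2i-1},a_{2i}$ be the upper and lower passages of $x_i$. The \emph{coarse type} of $x$ records the signs of the $x_i$ and the relative order of the $a_p$. In other words, it is the Gauss diagram spanned by $x$. The \emph{type} of $x$ also records which of the relations $a_q=a_p+1$, $a_p=1$, $a_p=2c$ hold. For each $k$ there are finitely many types.

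Let $\A_n$ be the $\B Q$-vector space of connected trivalent graphs with $2n$ oriented vertices, whose oriented edges are labeled by rational functions of $t$ with no pole at $1$. The relations are the usual ones: AS, IHX, linearity in the labels, edge reversal and holonomy \cite{GK,GR}. This is the space in which $z_n(K)$ lies.

\begin{definition}
A \emph{walk diagram of order $k$} consists of a type $\tau$ of $k$-tuples and a trivalent graph $\Gamma$, each edge of which is labeled by the product of
\begin{itemize}
\item a monomial $t^m$,
\item at most one symbol $g_{pq}(t^{\pm1})$, and
\item at most one symbol $g^0_{rs}(t^{\pm1})$,
\end{itemize}
where $p,q,r,s\in\{1,\dots,2k\}$. Its value on $D$ is the sum, over all tuples $x$ of type $\tau$, of the graph obtained from $\Gamma$ by substituting $g_{a_pa_q}$ and $g^0_{a_ra_s}$ for the symbols. A \emph{walk formula of order $k$} is a finite $\B Q$-linear combination $\Phi$ of walk diagrams of order at most $k$. We write $\langle\Phi,D\rangle$ for its value.
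\end{definition}

\begin{theorem}\label{thm.1}
There is an absolute constant $\kappa$ with the following property. For every $n\ge1$ there is a walk formula $\Phi_n$ of order $\kappa n$, computable from $n$, such that
$$
z_n(K)=\langle\Phi_n,D\rangle
$$
for every knot $K$ and every long diagram $D$ of $K$.
\end{theorem}

Goussarov's theorem \cite{GPV} expresses each single Vassiliev invariant as a count of Gauss subdiagrams. Theorem \ref{thm.1} is its analogue for the loop expansion, where one finite formula accounts for Vassiliev invariants of unbounded degree.

In the opposite direction, walk formulas always have finite degree for the null move, which defines the loop filtration \cite{GR}. A \emph{null box} is a disc in which $D$ is the pure braid $\sigma_1^2\sigma_2^2\sigma_1^{-2}\sigma_2^{-2}$, with each strand replaced by a parallel bundle that has as many upward as downward strands. We \emph{undo} the box by making its crossings descending, which turns it into a trivial braid.

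\begin{proposition}\label{prop.null}
Let $\Phi$ be a walk formula of order $k$, and let $D$ contain $k+1$ disjoint null boxes. If $D_I$ results from undoing the boxes in a subset $I$, then $\sum_I(-1)^{|I|}\langle\Phi,D_I\rangle=0$.
\end{proposition}

We turn to the cost of computation.

\begin{corollary}\label{cor.time}
A representative of $z_n(K)$, with all labels in $\Delta_K^{-1}\BQ[t^{\pm1}]$, can be computed in time $f(n)\,c^{O(n)}$ for some function $f$.
\end{corollary}

The next theorem shows that this is nearly optimal. The Exponential Time Hypothesis (ETH) states that $3$-SAT with $N$ variables cannot be solved in time $2^{o(N)}$.

\begin{theorem}\label{thm.2}
Assume ETH. There is no function $f$ for which the coefficient $a_{3n,2n}$ of the $n$th subdiagonal of the colored Jones function can be computed in time $f(n)\,c^{o(n/\log n)}$. The same holds for the list $z_1,\dots,z_n$.
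\end{theorem}

In particular, under ETH the exponent $\lceil k/2\rceil$ obtained in \cite{BBHS} for Vassiliev invariants of degree $k$ cannot be replaced by $o(k/\log k)$.

\begin{remark}
The coefficients of $\Phi_n$ come from an algorithm that uses a rational associator. We do not give them in closed form, and we do not know whether $g^0$ can be eliminated.
\end{remark}

\subsection{Plan of the proof}

We build a surgery presentation of $K$ from finitely many tiles, placed at the crossings and along the edges of $D$. It is a variant of the chain-mail link of Roberts \cite{Rb}. Chain-mail presents the double of a manifold. We double the exterior of $D^0$ and then change crossings in one half only, so that the other half is just a collar. The two halves account for the two Green functions.

Section \ref{sec.review} recalls the definition of $z_n$ and reduces Theorem \ref{thm.1} to Theorem \ref{thm.3}, which lists three properties of this link. They are proved in Sections \ref{sec.link}, \ref{sec.vertices} and \ref{sec.walks}. Section \ref{sec.cor} proves Corollary \ref{cor.time} and Proposition \ref{prop.null}, and Section \ref{sec.lower} proves Theorem \ref{thm.2}.

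\tableofcontents

\section{A review of the invariants $z_n$}\label{sec.review}

Put $\Lambda=\BQ[t^{\pm1}]$, and let $M^*$ denote the transpose of a matrix $M$ with $t$ inverted. We write $Z$ for the Kontsevich integral of framed tangles with bracketed ends \cite{LM}, and $\nu$ for its value on the unknot. By \cite{Kr,GK}, the invariant $z_n(K)$ is computed as follows.

\medskip\noindent
{\bf Step 1.} Choose an unknot $O$ and a framed oriented link $L\subset S^3\setminus O$, such that every component of $L$ has linking number zero with $O$ and surgery on $L$ turns $(S^3,O)$ into $(S^3,K)$. Draw $L$ as a tangle $T$ with $2m$ ends on a horizontal line, closed by $m$ nested cups, so that $O$ is a small circle around the first $m$ ends. We call these ends the \emph{gate}. We arrange that every component passes through the gate, and choose its base point there. Bracket the first $m$ ends from the left and the last $m$ from the right.

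The base points select lifts to the infinite cyclic cover of $S^3\setminus O$. The equivariant linking number is
$$
\lk(\alpha,\beta)=\sum_j \operatorname{link}(\tilde\alpha,t^j\tilde\beta)\,t^j\in\Lambda .
$$
Let $W=W^*$ be the matrix of these numbers for $L$, with the framings used on the diagonal.

\medskip\noindent
{\bf Step 2.} Compose $Z(T)$ with the value of $Z$ on the cups, inserting a bead $t^{\pm1}$ on each strand at the gate. Multiply each component by $\nu$, cut it at its base point, push the beads off the skeleton, and apply the inverse of the symmetrization map. The result has the form
\begin{equation}\label{eq.log}
\exp\Bigl(\tfrac12\sum_{\alpha,\beta}\operatorname{strut}(\alpha,\beta;W_{\alpha\beta})+Y_1+Y_2+\cdots\Bigr).
\end{equation}
Here $Y_v$ is a combination of connected unitrivalent diagrams with $v$ trivalent vertices, whose legs are colored by components of $L$ and whose edges are labeled by $\Lambda$.

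This step makes sense for any link whose components have linking number zero with $O$. Since $Z$ commutes with the deletion of strands, the terms of \eqref{eq.log} with all colors in a sublink are obtained by applying the step to that sublink alone.

\medskip\noindent
{\bf Step 3.} In $\exp(Y_1+Y_2+\cdots)$, glue the legs in pairs in all possible ways. When legs colored $\alpha,\beta$ are glued, multiply the label of the new edge by the corresponding entry of $-W^{-1}$. Let $z_n'$ be the sum of the resulting connected graphs with $2n$ vertices. Then
\begin{equation}\label{eq.zn}
z_n(K)=z_n'-\sigma_+u_n^+-\sigma_-u_n^- ,
\end{equation}
where $\sigma_\pm$ are the numbers of positive and negative eigenvalues of $W(1)$, and the constants $u_n^\pm$ are the values of $z'_n$ for a split unknot with framing $\pm1$.

\medskip
We need a name for quantities that count Gauss subdiagrams.

\begin{definition}
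A function $f(D;x)$ of a diagram and a $k$-tuple of its crossings is a \emph{Gauss function of order $d$} if
$$
f(D;x)=\sum_{j=0}^d\ \sum_{y_1,\dots,y_j}\varphi_j\bigl(\type(x,y_1,\dots,y_j)\bigr),
$$
where the $y_i$ run over the crossings and the $\B Q$-valued functions $\varphi_j$ do not depend on $D$.

A family of objects is \emph{indexed by crossings} if it is indexed by pairs $(x,\iota)$, where $x$ is a crossing and $\iota$ lies in a finite set that depends only on the type of $x$. A \emph{Gauss matrix} has rows and columns indexed by crossings, and entries $\sum_m f_mt^m$, where the sum has a finite range independent of $D$ and the $f_m$ are Gauss functions of the two indices.
\end{definition}

Orders add under multiplication, and summing over one of the arguments raises the order by one. Hence Gauss matrices are closed under sums, products and $*$.

\begin{theorem}\label{thm.3}
To every diagram $D$ of a knot $K$ one can assign a presentation $(O,L)$ as in Step~1, with the components of $L$ indexed by crossings, so that the following hold.
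\begin{enumerate}
\item[(a)] $\sigma_\pm$ are Gauss functions of order $1$.
\item[(b)] For each $v$ there is a finite list of connected diagrams $\Gamma_i$ with numbered legs and monomial labels, independent of $D$, such that
$$
Y_v=\sum_i\sum_{\alpha}f_i(D;\alpha)\,\Gamma_i(\alpha).
$$
Here $\alpha$ runs over the colorings of the legs, and the $f_i$ are Gauss functions of order $2v+3$.
\item[(c)] $W^{-1}$ is a fixed finite sum of products. The factors of each product are Gauss matrices, at most one copy of $g(t^{\pm1})$ or its transpose, and at most one copy of $g^0(t^{\pm1})$ or its transpose.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.1}, assuming Theorem \ref{thm.3}]
Substitute (a), (b) and (c) in \eqref{eq.zn}, and expand the matrix products. Every leg of $Y_v$ ends at a trivalent vertex, so each edge of a glued graph receives at most one entry of $W^{-1}$. The result is therefore a walk formula.

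A term uses diagrams with $v_1,v_2,\dots$ trivalent vertices, where $\sum v_i=2n$. They have at most $6n$ legs in total. Their coefficients require $\sum(2v_i+3)\le10n$ further crossings. Each of the at most $3n$ entries of $W^{-1}$ requires a number of crossings bounded by an absolute constant. This gives the bound $\kappa n$. The proof of Theorem \ref{thm.3} is constructive: it obtains all coefficients from finitely many truncated values of $Z$.
\end{proof}

\section{The surgery link of a diagram}\label{sec.link}

All choices in this section are made once for each type of crossing, and copied at every crossing of that type.

Draw the projection of $D$ in the plane $z=0$ of $\BR^3\subset S^3$. Call the ball $\{z\ge1\}\cup\{\infty\}$ the \emph{ceiling}. Join each crossing, and each of the two ends of the projection, to the ceiling by a vertical \emph{rope}. Remove from $S^3$ the ceiling, a small ball around each crossing, and thin tubes around the edges and ropes. Let $H$ be the closure of what remains, and let $\Sigma=\partial H$.

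The vertical rectangle between the edge $a$ and the ceiling meets $H$ in a disc $\Theta_a$, the \emph{curtain} of $a$. The $2c+1$ curtains cut $H$ into a ball. So $H$ is a handlebody, and its fundamental group, based far below the plane, is free on the positive meridians $m_a$ of the edges. Orient $\Theta_a$ so that $m_a$ crosses it positively.

We use three families of curves on $\Sigma$.
\begin{itemize}
\item For each edge $a$, the curve $B_a=\partial\Theta_a$.
\item For each crossing $x$, two curves called $R$-curves. One encircles the rope of $x$. The other lies on the sphere around $x$, and surrounds the two tubes of the lower strand of $D^0$ together with the arc joining them through the south pole.
\item For each crossing $x$ at which $D$ and $D^0$ differ, a curve $C_x$ on the sphere around $x$. It surrounds two neighboring edge tubes, one incoming and one outgoing, together with the quarter of the equator between them.
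\end{itemize}

Attaching $2$-handles to $H$ along the $R$-curves cuts the rope at each crossing and separates the two strands. The result is the exterior $X^0$ of the knot with diagram $D^0$, which is a solid torus. Surgery with framing $\pm1$ on a copy of $C_x$ pushed into $H$ puts a full twist into two strands next to $x$. For one of the two signs, which we call $\e_x$, this switches the crossing.

Fix a collar $\Sigma\times[0,3]\subset H$ with $\Sigma\times\{0\}=\Sigma$, and let $H^-$ be the smaller handlebody inside it. The link $L$ consists of
$$
B_1,\dots,B_{2c}\ \text{ at level }0,\qquad \text{the $R$-curves at level }1,\qquad \text{the $C_x$ at level }2 .
$$
All curves have the surface framing, except that we add $\e_x$ to the framing of $C_x$. We index $B_a$ by the crossing at which the edge $a$ ends.

\begin{lemma}\label{lem.surgery}
Surgery on $L$ turns $(S^3,B_{2c+1})$ into $(S^3,K)$.
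\end{lemma}

\begin{proof}
Surgery with the surface framing on disjoint curves in a surface has the following description: cut along the surface, attach $2$-handles along the curves on both sides, and glue the two compressed surfaces. We apply this at levels $0$ and $1$. The surgered manifold is then a union of three pieces.

Let $H'$ be the solid torus obtained by cutting $H$ along $\Theta_1,\dots,\Theta_{2c}$. Let $m\subset\Sigma$ be a circle around the tube of the last edge. It misses $B_1,\dots,B_{2c}$ and the $R$-curves, meets $B_{2c+1}$ once, and bounds a disc outside $H$.

The outer piece is the closure of $S^3\setminus H'$. By the preceding remarks it is a solid torus with meridian $m$, and $B_{2c+1}$ is isotopic to its core.

The middle piece is $\Sigma\times[0,1]$, with $2$-handles attached along $B_1,\dots,B_{2c}$ on one side and along the $R$-curves on the other. This is $X^0$ with a slightly shrunken copy of $H'$ removed. Both $X^0$ and $H'$ are solid tori with longitude $m$, and the two copies of $m$ are joined by the annulus $m\times[0,1]$. So the middle piece is a torus times an interval, and it matches $m$ with $m$.

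The inner piece is $X^0$ surgered along the $C_x$. This is the exterior of $K$, with its given orientation and with meridian $m$.
\end{proof}

We now slide $B_{2c+1}$ to make its linking numbers with $L$ vanish. Inside the ceiling, lay a thin flat band, the \emph{spine}, which follows the projection and crosses itself as $D$ does. Take $\Theta_{2c+1}$ and parallel copies of $\Theta_1,\dots,\Theta_{2c}$. Join each of these discs to the left side of the spine by a short band above the middle of its edge, respecting orientations. The union is an embedded disc $\Theta$. Put $O=\partial\Theta$.

The unknot $O$ arises from $B_{2c+1}$ by sliding once over each of $B_1,\dots,B_{2c}$. Hence it also becomes $K$ after surgery. The $B_a$ with $a\le2c$ miss $\Theta$, and the curves $R$ and $C_x$ cross it algebraically zero times. So all components of $L$ have linking number zero with $O$.

For use in Section \ref{sec.walks} we add auxiliary curves $N_a\subset H^-$, $1\le a\le2c$, on which no surgery is done. The curve $N_a$ lies near the crossing at the end of the edge $a$, and represents $m_am_{a+1}^{-1}$. Let $L^+$ be the union of $L$ and the $N_a$.

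It remains to form the gate. Push a small piece of each $B_a$, $a\le2c$, through the adjacent sheet of $\Theta$. Now every component of $L^+$ meets $\Theta$, in a uniformly bounded number of points. Join these points to the initial end of the spine by disjoint arcs in $\Theta$. Each arc runs to the middle of its curtain, through the short band, and back along the spine. Drag the intersection points along these arcs. This pulls out of $L^+$ a \emph{finger} for each point, with one strand on each side of $\Theta$. Then shrink $\Theta$ to a small disc containing the finger tips. Cutting off the tips, and unfolding the two rows of ends into one, gives the position required in Step 1. We choose a base point at one finger tip of each component, by a fixed rule.

\begin{proof}[Proof of Theorem \ref{thm.3}(a)]
Lemma \ref{lem.surgery}, applied to $D^0$, shows that surgery on the $B$- and $R$-curves alone gives $S^3$. Their ordinary linking matrix is thus unimodular of size $4c$. It vanishes on the span of the $2c$ curves $B_a$, so it has signature zero. In the new $S^3$ the $C_x$ lie in disjoint balls and have framings $\e_x$. Therefore $\sigma_\pm=2c+\#\{x:\e_x=\pm1\}$.
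\end{proof}

\section{Understanding the terms $Y_v$}\label{sec.vertices}

We first need Goussarov's theorem for framed singular knots. The argument follows the idea of \cite{GPV}. We include it because the statement there concerns ordinary knots.

Given $(D;x)$, flatten the crossings of the tuple $x$ to rigid vertices, and thicken the resulting graph by the blackboard framing. Call $f(D;x)$ an \emph{invariant} if it depends only on the coarse type of $x$ and on the isotopy class of this ribbon graph, with its two ends fixed. Say that $f$ has \emph{degree at most $d$} if its alternating sum vanishes over any $d+1$ modifications at distinct places. A modification is either the switch of a crossing outside $x$ or the insertion of a positive curl.

\begin{lemma}\label{lem.gpv}
An invariant of degree at most $d$ is a Gauss function of order $d$, whose coefficients $\varphi_j$ depend only on coarse types.
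\end{lemma}

\begin{proof}
We use induction on $d$, for tuples of all lengths at once. For $d=-1$ the invariant is zero. For each vertex, take the arc of the graph along which the knot first arrives at it. These arcs form a tree, which contains the initial point and all vertices. The tree, and the planar order of the other arcs around it, are determined by the coarse type of $x$.

Suppose first that no crossing lies on the tree. Make the crossings outside $x$ descending one at a time, in the order in which they are first met, and call the result $D'$. Let $f'(D;x,y)$ be $f(D;x)$ minus its value after $y$ is switched. This is an invariant of degree at most $d-1$, and
$$
f(D;x)=f(D';x)+\sum_y f'(D_y;x,y).
$$
Here $y$ runs over the crossings that get switched, and $D_y$ is the diagram just before the switch of $y$. The coarse type in $D_y$ of a tuple containing $x$ and $y$ is determined by its coarse type in $D$. By induction, the sum over $y$ has the required form.

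The complement of a neighborhood of the tree is a disc. Over this disc, the remaining arcs of $D'$ are unknotted and lie in separate layers, in a fixed order and with fixed ends. So the ribbon graph of $D'$ is determined by the coarse type of $x$ and the self-writhes $w_1,w_2,\dots$ of these arcs. The condition on curls says that $f(D';x)$ is a polynomial of degree at most $d$ in the $w_i$. Each $w_i$ is a sum over one crossing of $D$ of a function of its coarse type with $x$. This settles the special case.

In general, shrink the tree along itself into a small neighborhood of the initial point, dragging the other arcs behind it. This is an isotopy of the ribbon graph. It replaces each arc of the tree by a bundle of parallel strands, and each crossing outside $x$ by a rectangular grid of crossings. The new diagram $\tilde D$ has no crossing on its tree. A $j$-tuple of crossings of $\tilde D$ outside $x$ is a $j$-tuple $y$ of such crossings of $D$, together with positions in their grids. The sizes of the grids, and the coarse type for given positions, are determined by the coarse type of $(x,y)$. Summing over the positions turns the formula for $\tilde D$ into a formula of the same order for $D$.
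\end{proof}

Let $S$ be a list of $l$ components of $L^+$, and let $T_S$ be their part of the tangle of Step 1. Form the tuple $x$ of their $l$ indexing crossings. For each $B_a$ in $S$ with $a>1$, append to $x$ the crossing at which the edge $a$ begins.

\begin{lemma}\label{lem.satellite}
The coefficients of the degree $d$ part of $Z(T_S)$ are Gauss functions of $x$ of order $d$.
\end{lemma}

\begin{proof}
Fix the type of $x$, and the second entries $\iota$ of the indices in $S$. Off the spine, $T_S$ lies over the crossings in $x$, over the half-edges next to them, and over the edges $a$ with $B_a\in S$. There it is given by models that depend only on the fixed data. Everywhere else, $T_S$ consists of fingers running parallel along the spine. Which fingers these are, and their order across the spine, are also determined by the fixed data.

An edge of $D$ has no crossing in its interior, so a model lying over an edge or a half-edge can be absorbed into an adjacent crossing of $x$. It follows that $T_S$ is a satellite of the ribbon graph of $(D;x)$. Each vertex is replaced by a fixed tangle, each ribbon by a fixed number of parallel strands, and a fixed braid unfolds the ends at the initial point.

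The same satellite operation applies to every ribbon graph with the same coarse type. Composing it with $Z$ defines an invariant, with values in diagrams on a fixed skeleton. A crossing switch or a curl changes the satellite by inserting a framed pure braid, and $Z$ of such a braid is the identity in degree $0$. By functoriality of $Z$, the alternating sum over $d+1$ modifications vanishes in degree $d$. Now apply Lemma \ref{lem.gpv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.3}(b)]
A connected diagram with $v$ trivalent vertices has $l\le v+2$ legs and degree $d\le v+1$. If its colors form the list $S$, its contribution to \eqref{eq.log} can be computed from $T_S$ alone.

With the data fixed as above, Step 2 applies a fixed linear map to $Z(T_S)$, and this map does not lower degrees. So the degree $d$ part of the logarithm lies in a fixed finite-dimensional space of labeled diagrams. Its coordinates are polynomials of weighted degree at most $d$ in the coefficients of $Z(T_S)$. By Lemma \ref{lem.satellite} they are Gauss functions of $x$ of order $d$.

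The type records whether two passages are consecutive. We may therefore sum over the at most $l$ appended crossings, weighting by the condition that they are the correct ones. This gives Gauss functions of the colors, of order $d+l\le2v+3$. There are finitely many choices of the fixed data, so finitely many diagrams $\Gamma_i$ suffice.
\end{proof}

The same argument, applied to the struts for the link $L^+$, proves the following.

\begin{corollary}\label{cor.W}
The equivariant linking matrix of $L^+$ is a Gauss matrix.
\end{corollary}

\section{Converting to walks}\label{sec.walks}

In this section we invert $W$. Write $W_{RB}$, $W_{NC}$, and so on, for the blocks of the equivariant linking matrix of $L^+$. Put
$$
A_0=W_{RB},\qquad F=W_{CB},\qquad \e=\operatorname{diag}(\e_x).
$$
For $a\le2c$ the curtains $\Theta_a$ are disjoint from $O$ and from each other. Hence $W_{BB}=0$. For the same reason, if $\beta$ is a loop in $H$ that lifts to the cover, then $\lk(\beta,B_a)$ is the equivariant intersection number of $\beta$ with $\Theta_a$. This is the abelianized Fox derivative $\partial\beta/\partial m_a$, up to a monomial that depends on the lift of $\beta$ but not on $a$.

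The module $H_1(H^-;\Lambda)$ consists of the vectors in $\Lambda^{2c+1}$ with coordinate sum zero. Thus the row vector $\lk(\beta,B)$ identifies it with $\Lambda^{2c}$. Up to monomials, the rows of $W_{NB}$ are $e_a-e_{a+1}$, where the $e_a$ are the standard basis vectors and $e_{2c+1}=0$. So the $N_a$ form a basis. Moreover $W_{NB}^{-1}$ is a Gauss matrix, since up to those monomials its $(a,b)$ entry is $1$ for $a\le b$ and $0$ otherwise.

Define Gauss matrices
$$
U=W_{NB}^{-1}W_{NR},\qquad V=W_{NB}^{-1}W_{NC},\qquad Q=W_{RC}-A_0V,\qquad A=A_0-Q\e F .
$$
Expanding a loop $\beta\subset H^-$ in the basis $N$ gives
$$
\lk(\beta,R)=\lk(\beta,B)\,U,\qquad \lk(\beta,C)=\lk(\beta,B)\,V .
$$
The surface-framed parallels of the $R$-curves can be pushed into $H^-$ without crossing an $R$-curve. Those of the $C$-curves can be pushed there without crossing an $R$- or a $C$-curve. Hence, in the order $B,R,C$,
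\begin{equation}\label{eq.W}
W=\begin{bmatrix}
0&A_0^*&F^*\\
A_0&A_0U&A_0V+Q\\
F&FU&FV+\e
\end{bmatrix}.
\end{equation}

The walks enter through the next lemma.

\begin{lemma}\label{lem.fox}
Up to replacing $t$ by $t^{-1}$ throughout $P$ and $P^0$,
$$
A_0=E_0(I-P^0),\qquad A=E(I-P).
$$
Here $E_0$ and $E$ are block diagonal, with one block in $GL_2(\Lambda)$ for each crossing, and this block depends only on the type of the crossing.
\end{lemma}

\begin{proof}
Let $H_x$ be the part of $H$ in a vertical cylinder around the crossing $x$, with a base point $p$ at the bottom. Then $H_1(H_x,p;\Lambda)=\Lambda^4$, with a basis given by the meridians of the four half-edges. Attaching the two $2$-handles gives the exterior of the one-crossing tangle of $D^0$.

Suppose that this crossing has sign $s$, upper passage $i$ and lower passage $j$. Seen from below, its Wirtinger relations are
$$
m_j=m_{j+1},\qquad m_i=m_{j+1}^{s}\,m_{i+1}\,m_{j+1}^{-s}.
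$$
(The opposite convention replaces $s$ by $-s$ at all crossings.) So the kernel of the map from $\Lambda^4$ to the homology of the tangle exterior is free, with basis
$$
e_j-e_{j+1},\qquad e_i-t^se_{i+1}-(1-t^s)e_{j+1}.
$$
These give the rows $j$ and $i$ of $I-P^0$. The classes of the two $R$-curves generate the same kernel, so they form another basis. This proves the first formula, and also the second at the crossings where there is no $C_x$.

Now suppose that $C_x$ is present, and let $\mu$ be its meridian. Let $R$ be one of the two $R$-curves at $x$, and let $R^-,C_x^-$ be the copies of $R,C_x$ pushed into $H^-$. The vertical annulus between $R$ and $R^-$ shows that, in the complement of $C_x$,
$$
[R]=[R^-]+q[\mu],
$$
where $q\in\Lambda$ depends only on the local model. Taking linking numbers with $C_x$ gives $q=\lk(R,C_x)-\lk(R^-,C_x)=Q_{R,C_x}$. The annulus misses all other $C$-curves, so the other entries of $Q$ in this row vanish.

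Surgery on $C_x$ turns the collar into a collar again, since it amounts to regluing along a Dehn twist. The surgered $H_x$ therefore has the same module $\Lambda^4$, with the same four meridians as a basis. In it, $[C_x^-]+\e_x[\mu]=0$, so
$$
[R]=[R^-]-q\e_x[C_x^-].
$$
This is the row of $A$ indexed by $R$. Attaching the two $2$-handles now gives the exterior of the one-crossing tangle of $D$, by an identification that is the identity near the boundary of the cylinder. The comparison of bases above applies again, with $P$ in place of $P^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.3}(c)]
From \eqref{eq.W} and $\e^2=I$ we get
$$
\begin{bmatrix}I&0&0\\0&I&-Q\e\\0&0&I\end{bmatrix}
W
\begin{bmatrix}I&-U&-V\\0&I&0\\0&0&I\end{bmatrix}
=
\begin{bmatrix}0&A_0^*&F^*\\A&0&0\\F&0&\e\end{bmatrix}.
$$
Put $G=A^{-1}$ and $G_0=(A_0^*)^{-1}$. Then
$$
W^{-1}=
\begin{bmatrix}I&-U&-V\\0&I&0\\0&0&I\end{bmatrix}
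\begin{bmatrix}0&G&0\\G_0&G_0F^*\e FG&-G_0F^*\e\\0&-\e FG&\e\end{bmatrix}
\begin{bmatrix}I&0&0\\0&I&-Q\e\\0&0&I\end{bmatrix}.
$$
By Lemma \ref{lem.fox}, $G=gE^{-1}$ and $G_0=(g^0E_0^{-1})^*$, possibly with $t$ inverted in $g$ and $g^0$. All other matrices in the formula, as well as $E^{-1}$ and $E_0^{-1}$, are Gauss matrices.
\end{proof}

This completes the proofs of Theorems \ref{thm.3} and \ref{thm.1}.

\section{Proof of Corollary \ref{cor.time} and Proposition \ref{prop.null}}\label{sec.cor}

\begin{proof}[Proof of Corollary \ref{cor.time}]
Up to units, the entries of $\Delta_Kg$ and $g^0$ are minors of $I-P$ and $I-P^0$. They are Laurent polynomials of degree $O(c)$, computable in polynomial time. For each trivalent graph, store the numerator of its label as a Laurent polynomial with one variable for each of its $3n$ edges. There are $c^{O(n)}$ tuples to consider. Each contributes to a number of terms of $\Phi_n$ that is bounded in terms of $n$, and each contribution has $f(n)c^{O(n)}$ monomials, with coefficients of length polynomial in $c$.
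\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.null}]
All the $D_I$ have the same projection, and hence the same $g^0$. A tuple of at most $k$ crossings misses one of the boxes. Undoing that box preserves the type of the tuple. It suffices to show that it also preserves $g_{ab}$ for passages $a,b$ outside the box, for then the terms cancel in pairs.

The column $v_a=g_{ab}$ is the unique solution of $(I-P)v=e_b$, where we put $v_{2c+1}=0$. Inside the box these equations are homogeneous. They say that sending $m_a$ to the affine map with fixed point $v_a$ and ratio $t$ respects the Wirtinger relations.

The loop around each of the three bundles is then sent to a translation. Across the box, each meridian is conjugated by a word in these three loops. This word is a product of commutators, because all linking numbers of the braid vanish. Translations commute, so the word is sent to the identity. Thus the equations in the box amount to the equality of $v$ at the two ends of each strand, exactly as for the trivial braid.
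\end{proof}

\section{The lower bound}\label{sec.lower}

We use the weight system $W_J$ of \cite{BG,GL1}. Let $X_0,X_+,X_-$ be the standard basis of $\mathfrak{sl}_2$, and put $(X,Y)=\operatorname{tr}XY$. To evaluate $W_J$ on a chord diagram, place
\begin{equation}\label{eq.cas}
X_+\otimes X_-+X_-\otimes X_++\tfrac12X_0\otimes X_0-\tfrac12\lambda(\lambda+2)\,1\otimes1
\end{equation}
on each chord, multiply along the line, and take the scalar by which the product acts in the module of highest weight $\lambda$. The coefficient $a_{k,m}$ is a Vassiliev invariant of degree $k$. We normalize $h$ so that its weight system is the coefficient of $\lambda^m$ in $W_J$.

Let $\Gamma$ be a graph, and let $\mathcal G\to\Gamma$ be a homomorphism of simple graphs. A \emph{section} is a choice of one vertex of $\mathcal G$ over each vertex of $\Gamma$, such that the choices over adjacent vertices are adjacent.

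\begin{proposition}\label{prop.sections}
Let $\Gamma$ be trivalent, with $2n$ vertices and a given perfect matching, whose complement consists of $\gamma$ cycles. There are $2^{7n}$ knot diagrams, each constructible in time polynomial in $|\mathcal G|+n$, such that a signed sum of their invariants $a_{3n,2n}$ equals $2^{n+\gamma}$ times the number of sections.
\end{proposition}

\begin{proof}
Orient the $\gamma$ cycles. At each vertex $u$ of $\Gamma$, number the matching edge $1$, the incoming edge $2$ and the outgoing edge $3$. Let $\pi$ assign to each $u$ one of the four orderings
$$
123,\quad 213,\quad 312,\quad 321,\qquad\text{with signs}\quad +,\ -,\ -,\ + .
$$
Form a chord diagram with one chord for each edge of $\mathcal G$. Order the half-edges of $\mathcal G$ along the line first by the vertex $u$ of $\Gamma$ below them, then by their vertex in $\mathcal G$, then by the position in $\pi(u)$ of the edge below them, and finally by any fixed rule. Realize this chord diagram by a singular knot with quadratically many crossings.

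For a set $I$ of edges of $\Gamma$, resolve the double points over $I$ positively and the others negatively. This gives $4^{2n}2^{3n}$ knots $K_{\pi,I}$. Consider
$$
\sum_{\pi}\operatorname{sign}(\pi)\sum_I(-1)^{3n-|I|}\,a_{3n,2n}(K_{\pi,I}),
$$
where $\operatorname{sign}(\pi)$ is the product of the signs of the $\pi(u)$. Switch the crossings over each edge of $\Gamma$ one at a time. The inner sum then telescopes to the sum of the weight system of $a_{3n,2n}$ over all choices of one chord over each edge of $\Gamma$.

Fix such a choice. At $u$, let $v_1,v_2,v_3$ be the vertices of $\mathcal G$ on the three chosen edges. If $v_1\ne v_2$, then the orderings $123,213$ give the same chord diagram, and so do $312,321$. If $v_1=v_2\ne v_3$, the same is true of $123,312$ and of $213,321$. In both cases the sum over $\pi(u)$ vanishes. So only sections contribute.

For a section, the sum over $\pi(u)$ replaces the product of the three operators at $u$ by $[[Y_1,Y_2],Y_3]$, where $Y_i$ is the operator on the chord over edge $i$. The scalar term of \eqref{eq.cas} is killed by these commutators. We are left with products of $2n$ elements of $\mathfrak{sl}_2$. Applying them to the highest weight vector shows that the coefficient of $\lambda^{2n}$ is obtained by applying to each factor the functional $\xi$ with $\xi(X_0)=1$ and $\xi(X_\pm)=0$.

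In $\mathfrak{sl}_2$ we have $[[Y_1,Y_2],Y_3]=2(Y_2,Y_3)Y_1-2(Y_1,Y_3)Y_2$. Write $(X,Y)=2\xi(X)\xi(Y)+(X,Y)_\perp$. Then
$$
\xi([[Y_1,Y_2],Y_3])=2\xi(Y_1)(Y_2,Y_3)_\perp-2\xi(Y_2)(Y_1,Y_3)_\perp .
$$
Thus exactly one edge at each vertex carries $X_0$, and it is never edge $3$. Every edge outside the matching is edge $3$ at one of its ends. So the edges carrying $X_0$ are exactly those of the matching. Each vertex contributes $2$, each matching edge $\frac12$, and each cycle the dimension $2$ of the span of $X_\pm$. The product is $2^{n+\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.2}]
Marx \cite[Corollary 6.3]{Ma} proved that, under ETH, the existence of a section cannot be decided in time $f(\Gamma)|\mathcal G|^{o(k/\log k)}$, where $\Gamma$ is an arbitrary graph with $k$ edges.

We reduce to the trivalent case. Discard the isolated vertices of $\Gamma$. Add three vertices adjacent to all others, both in $\Gamma$ and in $\mathcal G$. Now all degrees are at least $3$, and the number $n$ of edges is $O(k)$. Replace each vertex of degree $d$ by a $d$-cycle, with one old edge at each new vertex. Put a copy of the old fiber over each new vertex, and join corresponding copies over the edges of the cycle. The sections are unchanged. The new graph is trivalent with $2n$ vertices, and the old edges form a perfect matching. Proposition \ref{prop.sections} now gives the first assertion.

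For the second, recall that the logarithm of the symmetrized Kontsevich integral of a zero-framed knot contains no trees. A connected diagram of degree $k$ with $m$ legs has $k-m+1$ loops, and the $\mathfrak{sl}_2$ weight of any diagram with $m$ legs has degree at most $m$ in $\lambda$. So only connected diagrams with at most $n+1$ loops affect $a_{3n,2n}$. This coefficient is therefore a fixed polynomial in finitely many Taylor coefficients of $\Delta_K,z_1,\dots,z_n$, and $\Delta_K$ is computable in polynomial time.
\end{proof}

\end{document}
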